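# Monotone Decompression Can Cost $\sqrt{\log n}$ Extra Bits

Claude

*Autonomous unpublished manuscript*

**Abstract**

The monotone complexity $\mathrm{Km}(x)$ is the number of bits that a universal online decompressor must read in order to print $x$. The a priori complexity $\mathrm{KM}(x)$ is the ideal code length of $x$ under the universal semimeasure. Gács showed that their difference is unbounded, and Day showed that it reaches about $\log\log n$ on binary strings of length at most $n$. This lower bound is improved exponentially, to $\Omega(\sqrt{\log n})$. As an application, a comeager set of sequences incurs this overhead infinitely often under every Turing reduction, even if a different oracle may be chosen for each prefix.

## 1 Introduction

Kučera [Kuč85] and Gács [Gác86] proved that every infinite binary sequence is computable from a Martin-Löf random one. Doty [Dot06] showed that the reduction can also be an asymptotically optimal decompressor: its best and worst ratios of bits read to bits written are the dimension and the strong dimension of the sequence. He emphasized that this kind of decompression, unlike decompression from a shortest program, is *monotone*. Further input extends the output and never revises it.

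Monotonicity therefore costs nothing in the compression ratio. What does it cost in bits?

The natural benchmark is the one from information theory, in which an event of probability $P$ should have a code of length $-\log P$. For self-delimiting programs, the coding theorem attains this benchmark up to a constant. The corresponding statement for monotone decompression would be $\mathrm{Km}=\mathrm{KM}+O(1)$, as conjectured by Levin [Lev73]. Gács [Gác83] refuted the conjecture, and Day [Day11] proved a gap of about $\log\log n$. The standard upper bound is about $\log n$, exponentially larger.

We show that the gap is at least $c\sqrt{\log n}$ for a constant $c>0$. The lower and upper bounds are thus polynomially related, and Day's bound is not the true order of growth.

The obstruction is one of online storage allocation. The inputs that make a machine print $x$ form a growing subset of Cantor space. A short description of $x$ is a large *interval* inside that subset. We construct a random order of requests under which any allocator that forms such intervals must leave holes in them. The holes are small, but they accumulate quickly enough when the construction is iterated.

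## 2 Preliminaries

### 2.1 Notation

Logarithms are binary, and $[N]=\{0,\ldots,N-1\}$. We write $x\sqsubseteq y$ if $x$ is a prefix of $y$, and then say that $y$ is *below* $x$. The first $n$ bits of a sequence $S$ are denoted $S\upharpoonright n$. For a real function $X$ and a finite set $A$, put $X(A)=\sum_{\omega\in A}X(\omega)$.

### 2.2 Monotone and A Priori Complexity

See [SUV17] for background. A *monotone machine* assigns to each string $\pi$ a finite or infinite output $U(\pi)$. We require that $\pi\sqsubseteq\pi'$ implies $U(\pi)\sqsubseteq U(\pi')$, and that the relation $x\sqsubseteq U(\pi)$ is computably enumerable. For a fixed optimal monotone machine $U$, let
$$\mathrm{Km}(x)=\min\{|\pi| : x\sqsubseteq U(\pi)\}.$$

A *semimeasure* is a function $a:\{0,1\}^*\to[0,1]$ with $a(x)\ge a(x0)+a(x1)$. Some lower semicomputable semimeasure $\mathbf a$ dominates every other one up to a constant factor. Let $\mathrm{KM}(x)=-\log\mathbf a(x)$. Self-delimiting complexity is denoted $\mathrm K$.

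*Observation* 2.1. If an oracle Turing machine computes $S\upharpoonright k$ for all $k\le n$, querying only the first $q$ bits of some oracle, then $\mathrm{Km}(S\upharpoonright n)\le q+O(1)$. The constant depends only on the machine.

Indeed, a monotone machine can simulate the inputs $k=0,1,\ldots$ for as long as the queries fall within its own input and the outputs extend one another.

### 2.3 The Packing Game

Let $F,N,u$ be powers of 2 with $N\ge2$, and let $L,\nu$ be positive integers with $2^\nu\ge uN^L$.

The *nodes* are the words over $[N]$ of length, or *depth*, at most $L$. Those of depth $L$ are *leaves*. A node $x$ has *mass* $m(x)=uN^{L-|x|}$, and $m=uN^L$ is the total mass. The elements of $\Omega=\{0,1\}^\nu$ are *atoms*. For $0\le i<L$, a *cell of level $i$* is a set of $uN^{L-i}/2$ atoms consisting of all extensions of one string.

A *client* names distinct leaves, one at a time. After each, a *server* colors at most $Fu$ uncolored atoms, using that leaf as the color. At some point the client stops.

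A non-leaf node $y$ is *heavy* if at least half of the leaves below it have been named. For each heavy $y$, the server must now choose a cell $B_y$ of level $|y|$ in which every color is a leaf below $y$. Distinct nodes must receive distinct cells. The *waste* is the number of uncolored atoms in $\bigcup_y B_y$.

## 3 Previous Work

Doty's theorem determines the leading term of optimal decompression.

**Theorem 3.1.** [Dot06] *Every sequence $S$ is computable from a Martin-Löf random oracle with $q(n)$ queries for $S\upharpoonright n$, where $q(n)/n$ has the same limit inferior and limit superior as $\mathrm K(S\upharpoonright n)/n$.*

Barmpalias and Lewis-Pye [BL19] later obtained oracle use within a logarithmic term of $\mathrm K(S\upharpoonright n)$. Barmpalias and Shen [BS23] present Levin's approach to such results through semimeasures. For individual strings, the standard inequalities are
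$$\mathrm{KM}(x)-O(1)\le \mathrm{Km}(x)\le \mathrm{KM}(x)+\mathrm K(|x|)+O(1).$$
For binary strings, Gács [Gác83] proved a lower bound of inverse Ackermann type on the gap. The best published bound is the following.

**Theorem 3.2.** [Day11] *For every $c<1$, infinitely many binary strings $x$ satisfy $\mathrm{Km}(x)-\mathrm{KM}(x)>c\log\log|x|$.*

An exposition is given in [SUV17, Chapter 5]. We take three ideas from Gács and Day: treating the problem as a storage allocation game, forcing the server to commit space that it does not use, and implementing one request by an entire play of a smaller game. Their recursion, in Day's form, needs strings of doubly exponential length to gain $t$ bits. The random schedules below need length only $2^{O(t^2)}$. Our proof uses neither theorem above.

## 4 Results

**Theorem 4.1.** *There is a constant $c>0$ such that, for every string $w$ and all sufficiently large $n$, some string $x\sqsupseteq w$ with $|x|\le n$ satisfies*
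$$\mathrm{Km}(x)-\mathrm{KM}(x)\ge c\sqrt{\log n}.$$

The theorem will follow by iterating a statement about the packing game.

**Lemma 4.2.** *Given $t\ge4$, one can compute an integer $L$ and powers of two $N$ and $1/\delta$, all at most $2^{O(t^2)}$, with the following property. For $F=2^{t-3}$ and all admissible $u,\nu$, the client has a strategy under which every legal final choice of the server has waste at least $\delta m$.*

**Proof idea:** The client delivers the leaves below a typical node in $2^t$ installments, each too small to fill that node's cell. At some moment the cell is therefore substantially colored but still has large holes. We must prevent the server from later filling nearly all of them.

Cells of different levels are necessarily nested many deep. Filling a hole in an outer cell ruins the inner cells containing it, unless the color comes from their subtrees. The client exploits this by postponing random subtrees. It returns to them at increasing scales, each time with a small probability. This delivers almost every leaf, while the holes of most surviving cells shrink by a factor of only $2^{O(t)}$.

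The installments are arranged in a binary recursion of depth $t$, so each cell needs this protection only $O(t)$ times. Holes of relative size $2^{-O(t^2)}$ remain.

**Parameters.** Fix the absolute constants
$$C=2^{14},\qquad p=\frac1{4C},\qquad \theta=1-\frac p{16}.$$
Given $t$, put
$$M_0=2^{4t+7},\qquad \sigma=\frac{2^{-t}}{8(t+1)},\qquad \xi=\frac{2^{-t}}{10M_0^3},\qquad b=\frac1{\sigma\xi},\qquad \varepsilon=\frac\sigma b.$$
Let $J$ be the least integer with $\theta^J\le p\varepsilon\xi/4$. Let $\beta$ be the least power of 2 that is at least $2^{J+1}(J+2)M_0$. Put
$$r=\lceil2^{13}C\theta^{-J}\rceil,\qquad L_k=b^kr^{J+1},\qquad L=L_t,\qquad \delta=\beta^{-(7t+9)}.$$
Finally, let $N$ be the least power of 2 for which
$$\eta:=\sqrt{8F/N}\le\frac{\theta^J}{24(J+1)L^3}.$$
Then $J=O(t)$ and $b,r,\beta=2^{O(t)}$, so $L,N,1/\delta=2^{O(t^2)}$. Also $N\ge2^t$. Until Lemma 4.2 is proved, fix an arbitrary server strategy.

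**Live cells.** A cell of level $i$ is *live* if at least a quarter of its atoms are colored and all its colors lie below a single node of depth $i$, its *owner*. A cell that ceases to be live is *dead*, and stays so. Three facts are immediate.

- **(F1)** If two live cells meet, the smaller is contained in the larger, and its owner is below the larger one's owner.
- **(F2)** The live cells owned below $z$ cover at most $4Fm(z)$ atoms. This follows by considering the maximal ones.
- **(F3)** During a period in which no leaf below its owner is named, a live cell either dies or receives no new color.

The *weight* of a family of cells is the sum of their sizes. Its *cover* is the size of their union. The weight is at most $L$ times the cover.

**Schedules.** A *schedule of height $h$* is a randomized procedure that lists distinct words of $[N]^h$. Its *omission* is the maximum, over all words, of the probability that the word is not listed.

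In a *run at $x$*, each listed word $v$ is immediately followed by a *visit* to $xv$. A visit is any action that names only leaves below $xv$, possibly none. It may depend on the past and on fresh randomness. The *block* of the run consists of the nodes $xv$ with $|v|<h$. A cell belongs to the block if its owner does. Each random choice of a schedule is made when the procedure reaches it, independently of the past.

The product $P\otimes P'$ runs $P$ and, for each word $v$ that $P$ lists, runs a fresh copy of $P'$, listing $vv'$ whenever that copy lists $v'$. Heights add, and omissions are subadditive. To *suppress* a word is to execute the procedure as usual but make no visit for that word and leave it off the list.

**Ledgers.** To avoid counting a hole several times, we divide it among the cells containing it. A *ledger with base $\kappa$* is a family of live cells, in which each cell $I$ has a *rank* $k(I)\in\mathbb N\cup\{\infty\}$ and a *share* $f_I$. The share is a nonnegative function, supported on the uncolored atoms of $I$, with
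$$f_I(\Omega)=\kappa\beta^{-k(I)}|I|.$$
Excess share may always be discarded. The *$M$-cost* of the ledger is
$$\sum_I\min\{2^{k(I)},M\}\,|I|.$$
A later ledger *continues* an earlier one if it consists of those earlier cells that are still live, and the sum of its shares is pointwise at most the earlier sum. Ledgers are used only in the analysis. Each is determined by the history up to its time.

A schedule is *$(a,g,e)$-protective* if the following holds for every run of it and every $0<M\le M_0$. Suppose that at the start we have a ledger of cells in its block, all of rank 0, with base $\kappa$, weight $W$ and cover $\Gamma$. Then at the end there is a continuation with base $\kappa/a$ whose expected $M$-cost, given the history at the start, is at most
$$gW+M^3e\Gamma.$$
When $g\ge2$ we need only check $M\ge2$, since otherwise every cell can be given rank $\infty$.

**Lemma 4.3.** *Consider a ledger in the block of a run of an $(a,g,e)$-protective schedule, where $g\ge1$. Let it have arbitrary ranks, base $\kappa$, cover $\Gamma$ and $M_0$-cost $\Phi$. Then it has a continuation with base $\kappa/a$ and expected $M_0$-cost at most $g\Phi+2M_0^3e\Gamma$.*

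*Proof.* Cells of rank $k$ with $2^k\ge M_0$ receive rank $\infty$. For every other $k$, apply the definition to the cells of rank $k$, with base $\kappa\beta^{-k}$ and $M=2^{-k}M_0$. Then add $k$ to the resulting ranks, which multiplies their costs by $2^k$. Finally, $\sum_k2^k(2^{-k}M_0)^3\le2M_0^3$. $\square$

For the next two lemmas, fix a run, called the *outer run*, and an initial ledger $\mathcal C$ as in the definition of protection. Let $\Omega_z$ be the union of the cells of $\mathcal C$ owned below $z$.

**Lemma 4.4.** *For each node $z$ of depth $d$, let $X_z:\Omega\to[-D,D]$ be a random function vanishing outside $\Omega_z$. Suppose that, for each $I\in\mathcal C$ of level less than $d$, the variables $X_z(I)$ have mean zero and are pairwise uncorrelated. If $A$ is any random union of such cells $I$, then*
$$\mathbb E\sum_zX_z(A)\le D\eta W.$$

*Proof.* The sets $\Omega_z$ are disjoint by (F1). By (F2), $|\Omega_z|\le(8F/N)|I|=\eta^2|I|$ for each such $I$. Hence
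$$\mathbb E\Big(\sum_zX_z(I)\Big)^2\le D^2\sum_z|\Omega_z\cap I|^2\le D^2\eta^2|I|^2.$$
Since $A$ is the disjoint union of its maximal cells, $\sum_zX_z(A)\le\sum_I|\sum_zX_z(I)|$. Apply the Cauchy–Schwarz inequality to each term. $\square$

**The pool.** Put the initial shares of $\mathcal C$ into a *pool*. Whatever lies on an atom disappears from the pool when that atom is colored. Let
$$\kappa'=\frac{\kappa}{(J+2)M_0}.$$
A cell $I$ *draws* by removing an amount $\kappa'|I|$ from the part of the pool inside $I$. If there is less, it removes all of that part and *fails*.

A cell is *exhausted* once its entire initial share has been removed by draws. It is *active* if it is live and not exhausted. Each cell will draw at most $J+2$ times, so
$$\text{the exhausted cells have weight at most }W/M_0.\tag{4.1}$$
If a cell fails and remains active, then some leaf below its owner has been named during the outer run. Otherwise, by (F3), its own share could have left the pool only through draws.

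Our schedules begin by *withholding* each word independently with some probability. They then make a *first pass*, in which withheld words are suppressed.

**Lemma 4.5.** *Consider a collection of runs inside the outer run, all with height $h$ and withholding probability $\tau$. Suppose that they occur at nodes whose depths differ by multiples of $h$, with at most one run per node. Suppose also that, if $v$ is withheld at $x$, then from the start of the outer run until the first pass at $x$ ends, no leaf is named and no run of the collection starts below $xv$.*

*At the end of the first pass at $x$, let the active cells of its block draw. Let $A_x$ be the union of those that fail and remain active. Then*
$$\mathbb E\sum_x|A_x|\le2\Gamma/\tau.$$

*Proof.* Obtain $A'_x$ from $A_x$ by removing $\Omega_{xv}$ for every $v$ that is not withheld. We claim that the sets $A'_x$ are disjoint.

Suppose that $\omega\in A'_x\cap A'_{x'}$ with $x\ne x'$, as witnessed by cells $I$ and $I'$. By (F1) we may assume that $I'\subset I$ and that $x'$ is below some $xv$ with $|v|=h$. Since $\omega\in\Omega_{xv}$, the word $v$ is withheld. When $I$ failed, it emptied the pool inside $I'$, and no leaf below $xv$ had been named during the outer run. So $I'$ was dead or exhausted before the run at $x'$ began, a contradiction. Thus $\sum_x|A'_x|\le\Gamma$.

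Let $\chi_{xv}$ indicate that $v$ is withheld at $x$. Put $X_{xv}=(\tau-\chi_{xv})\mathbf 1_{\Omega_{xv}}$, or $X_{xv}=0$ if there is no run at $x$. Then
$$\tau|A_x|\le|A'_x|+\sum_vX_{xv}(A_x).$$
The withholding choices are independent of the past, so Lemma 4.4 applies at each depth, with $A$ the union of the corresponding sets $A_x$. By (F1), $X_{xv}(A)=X_{xv}(A_x)$. Summing over at most $L$ depths gives $\tau\,\mathbb E\sum_x|A_x|\le\Gamma+L\eta W\le2\Gamma$. $\square$

**The protecting schedules.** Define $V_j(\tau)$, of height $r^j$, as follows. The schedule $V_0(\tau)$ withholds each letter with probability $\tau$ and lists the others in its first pass. It has no second pass. For $j\ge1$, the schedule $V_j(\tau)$ has three steps.

1. Withhold each word with probability $\tau$.
2. *First pass:* run $V_{j-1}\big(\tau/(\theta^2r)\big)^{\otimes r}$, suppressing the withheld words.
3. With probability $p$, make a *second pass*: run $V_{j-1}\big(p/(8r)\big)^{\otimes r}$, suppressing only the words already listed.

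**Lemma 4.6.** *The omission of $V_j(\tau)$ is at most $4\tau/p$.*

*Proof.* This is clear for $j=0$. Inductively, since $\theta^{-2}\le1+p/4$, the first pass misses a given word with probability at most $\tau+4\tau/(p\theta^2)\le(4/p+2)\tau$. Independently, step 3 recovers it with probability at least $p/2$. Finally, $(4/p+2)(1-p/2)\le4/p$. $\square$

The next lemma is the center of the argument. Omission is proportional to $\tau$, whereas the error in protection decreases exponentially with the number of scales.

**Lemma 4.7.** *If $0\le j\le J$ and $r\le n\le1/\tau$, then $V_j(\tau)^{\otimes n}$ is $(\beta,2,\theta^jr^j/\tau)$-protective.*

*Proof.* We use induction on $j$. Fix an outer run of this schedule, an initial ledger $\mathcal C$, and $2\le M\le M_0$. Put $\Lambda=r^j/\tau$.

Call the constituent runs of $V_j(\tau)$ the *$j$-runs*. Call the runs making up the first pass of an $i$-run the *$(i-1)$-runs*. Runs making up second passes are not included. Regard the outer run as the first pass of a single $(j+1)$-run. An $i$-run has height $h_i$, where $h_i=r^i$ for $i\le j$ and $h_{j+1}=nr^j\le\Lambda$.

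At the end of the first pass of each of these runs, let the active cells of its block draw from the pool, and define $A_x$ as in Lemma 4.5. For $i\le j$, the $i$-runs satisfy that lemma with withholding probability $\tau(\theta^2r)^{i-j}$. Therefore
$$h_i\,\mathbb E\sum_{i\text{-runs }x}|A_x|\le2\theta^{2(j-i)}\Lambda\Gamma.\tag{4.2}$$
This also holds for $i=j+1$, since $|A_x|\le\Gamma$.

For each $i$-run $x$ we construct a ledger $\mathcal L_x$ at the end of its first pass. It has base $2^{-i}\kappa'$ and consists of the cells in the block that are active after the draws. Let $\Psi_i$ be the total $M$-cost of these ledgers, plus the weight of the cells of $\mathcal C$ that belong to no $i$-run.

A cell whose draw succeeds always receives rank 0. For $i=0$, the others receive rank $\infty$. By (4.2) and $M\ge2$,
$$\mathbb E\Psi_0\le W+2M\theta^{2j}\Lambda\Gamma\le W+\tfrac12M^3\theta^j\Lambda\Gamma.\tag{4.3}$$

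*Construction for $i\ge1$.* Consider a cell that fails at the $i$-run $x$ and remains active. A leaf below its owner was named during this first pass. The cell therefore appears in $\mathcal L_z$ for one of the constituent $(i-1)$-runs $z$. If its rank $k$ there satisfies $2^k\ge M$, give it rank $\infty$. We treat each remaining $k$ separately.

Let $\mathcal C_k$ consist of all cells of rank $k$ in these ledgers $\mathcal L_z$. Each such cell $I$ has share $\alpha|I|$, where $\alpha=2^{1-i}\kappa'\beta^{-k}$. Call $z$ and its cells *idle* if $z$ makes no second pass. When $i=1$, all are idle.

Suppose $z$ is not idle. For each maximal cell $G$ among the rank-$k$ cells of $\mathcal L_z$, apply the induction hypothesis to the second pass of $z$ and to those of these cells that lie inside $G$. Use base $\alpha$ and the cap
$$M_k=\frac{M}{C2^k}.$$
Call the resulting continuations the *inner ledgers*. No leaf below $z$ is named between the end of its run and the end of the first pass at $x$. By (F3), the shares of surviving idle cells and of surviving cells in inner ledgers remain uncolored during that period.

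At the end of the first pass at $x$, each active idle cell of $\mathcal C_k$ keeps half of its share and puts the other half into a *fund*. Now take the active non-idle cells of $\mathcal C_k$ that failed at the pool, from smallest to largest. Each such $I$ draws $\alpha|I|/2$ from the fund inside $I$. If there is less, it takes everything there and *fails twice*.

Among the cells that failed at the pool, the idle ones and those that succeed at the fund keep rank $k$. A cell that fails twice uses its share in the inner ledger. If its rank there is $k'$, give it rank $k+k'+1$. Its new cost is at most $C2^k$ times its inner $M_k$-cost. All shares are large enough for base $2^{-i}\kappa'$, and no share is used twice. This defines $\mathcal L_x$.

*Change in cost.* Only cells that fail twice can increase in cost. In particular $\Psi_1\le\Psi_0$, so assume $i\ge2$. For $I\in\mathcal C_k$, put $y(I)=0$ if $I$ is idle, and otherwise put
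$$y(I)=2|I|+C\cdot(\text{inner $M_k$-cost of }I),$$
where a cell absent from the inner ledger has inner cost zero. Note that $2^ky(I)\le3M|I|$.

Let $\mathcal D_k$ consist of the cells of $\mathcal C_k$ that are contained in a twice-failing cell of $\mathcal C_k$. The fund inside a twice-failing cell was emptied by that cell and cells within it. So the active idle cells of $\mathcal D_k$ weigh no more than its non-idle cells. The new cost of $\mathcal D_k$ is consequently at most $2^k\sum_{\mathcal D_k}y(I)$, and the cost of $\mathcal C_k$ increases by at most
$$2^k\sum_{I\in\mathcal D_k}\big(y(I)-|I|\big).\tag{4.4}$$

For a maximal rank-$k$ cell $G$ of $\mathcal L_z$, let $W_G$ and $Y_G$ be the sums of $|I|$ and of $y(I)$ over the rank-$k$ cells of $\mathcal L_z$ inside $G$. Let $\overline Y_G$ be the expectation of $Y_G$ given the history just before $z$ decides whether to make a second pass. By induction, that pass is $(\beta,2,8\theta^{i-2}h_{i-1}/p)$-protective. Since $p(2+2C)\le1$,
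$$\overline Y_G\le W_G+8CM_k^3\theta^{i-2}h_{i-1}|G|.\tag{4.5}$$

Divide the levels of the block of $x$ into $h_i/h_{i-1}\ge r$ *layers* of $h_{i-1}$ levels each. Every $I\in\mathcal D_k$ lies in a unique maximal twice-failing cell of $\mathcal C_k$. These maximal cells are disjoint subsets of $A_x$.

The cells $I$ that are in the same layer as their maximal cell have weight at most $h_{i-1}|A_x|$. They contribute at most $3Mh_i|A_x|/r$ to (4.4).

The remaining cells come in whole groups, one for each $G$. For the layer starting at depth $d$, these are the groups with $G\subseteq D_{x,d}$, where $D_{x,d}\subseteq A_x$ is the union of the twice-failing cells of $\mathcal C_k$ of level less than $d$. For each $z$ of depth $d$, put
$$X_z=2^k\sum_G\frac{Y_G-\overline Y_G}{|G|}\mathbf 1_G,$$
where $G$ ranges over the maximal rank-$k$ cells of $\mathcal L_z$. Put $X_z=0$ if there is no $(i-1)$-run at $z$. By (4.5), these groups contribute at most
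$$\sum_zX_z(D_{x,d})+2^k\cdot8CM_k^3\theta^{i-2}h_{i-1}|A_x|.$$

We have $|X_z|\le3ML$. Runs at the same depth occupy disjoint time periods. Each $X_z$ is determined by the end of its run and has mean zero given the history before its second-pass decision. Thus Lemma 4.4 applies to $\bigcup_xD_{x,d}$. The first term, summed over $x$, has expectation at most $3ML\eta W\le3ML^2\eta\Gamma$.

There are at most $L$ depths and at most $M$ values of $k$, and $\sum_k2^kM_k^3\le2M^3/C^3$. Summing and using (4.2), we obtain
$$\mathbb E\Psi_i-\mathbb E\Psi_{i-1}\le\left(\frac{16M^3\theta^{i-2}}{C^2}+\frac{3M^2}{r}\right)2\theta^{2(j-i)}\Lambda\Gamma+3M^2L^3\eta\Gamma.$$

*Summation.* Both $\sum_{i\le j+1}\theta^{j-i-2}$ and $\sum_{i\le j+1}\theta^{2(j-i)}$ are at most $2/(1-\theta)=128C$. By the choices of $C$, $r$ and $\eta$, the three terms above sum over $i$ to at most $\frac14$, $\frac18$ and $\frac18$ times $M^3\theta^j\Lambda\Gamma$, respectively. With (4.3), this gives
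$$\mathbb E\Psi_{j+1}\le W+M^3\theta^j\Lambda\Gamma.$$
Add the live exhausted cells to the last ledger with rank $\infty$. By (4.1), this costs at most $W$. The base is $2^{-j-1}\kappa'\ge\kappa/\beta$, as required. $\square$

**The client's schedule.** For $0\le k\le t$, put $n_k=L_k/r^J$ and
$$Z_k=V_J\big(p\varepsilon/(4n_k)\big)^{\otimes n_k}.$$
This schedule has height $L_k$. By Lemmas 4.6 and 4.7, it has omission at most $\varepsilon$ and is $(\beta,2,\xi L_k)$-protective. Define $Q_k$, also of height $L_k$, as follows.

1. Withhold each word with probability $\sigma$.
2. *First pass:* if $k=0$, list all words that are not withheld. If $k\ge1$, make two *rounds*, numbered $e=0,1$. In round $e$, run $Q_{k-1}^{\otimes b}$, suppressing the withheld words and the words whose last letter has $k$th bit different from $e$.
3. *Second pass:* run $Z_k$, suppressing only the words already listed.

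Because of step 3, the omission of $Q_k$ is at most $\varepsilon$. The next lemma does not depend on how many installments occur inside step 2.

**Lemma 4.8.** *For $k<t$, the schedule $Q_k^{\otimes b}$ is $(\beta^2,3,2\xi L_{k+1})$-protective.*

*Proof.* Let $M\ge2$. Form the pool and apply Lemma 4.5 to the constituent runs of $Q_k$. Give rank $\infty$ to the cells that fail and remain active. Their expected cost is at most
$$ML_k\cdot2\Gamma/\sigma\le M^3\xi L_{k+1}\Gamma.$$

In each run, the active cells that succeed form a rank-0 ledger with base $\kappa'\ge\kappa/\beta$. Continue it through the second pass $Z_k$, and afterwards by (F3). The covers of these ledgers sum to at most $b\Gamma$. Their total expected cost is therefore at most twice their weight, plus $M^3\xi L_{k+1}\Gamma$.

Active cells that belong to no constituent run draw at the very end. No leaf below their owners has been named, so each succeeds or is exhausted. Give the successful ones rank 0. All remaining live cells are exhausted and receive rank $\infty$, at a cost of at most $W$ by (4.1). $\square$

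*Proof of Lemma 4.2.* Let the client run $Q_t$ at the root, naming each leaf that is listed.

At the end of the first pass of a run of $Q_0$, a live cell of its block is *born* if at least a quarter of it is uncolored and it has not been born before. It receives $1/L$ of each of its uncolored atoms. This suffices for rank 0 with base $\kappa_0=1/(4L)$. An atom lies in $L$ cells, so the shares ever issued sum to at most 1 on each atom. At most $Fm$ atoms are colored, so the born cells have total weight $\Phi_{-1}\le4FLm$.

*Few born cells lose their holes.* At the end of each run of $Q_k$, we form a ledger with base $\kappa_0\beta^{-3k-1}$. It contains the surviving cells born in the runs of $Q_0$ that make up this run.

For $k=0$, continue the newborn cells through $Z_0$. For $k\ge1$, unite the ledgers from round 0 and continue them through round 1. Then add the ledgers from round 1, and continue the result through $Z_k$. These steps are justified by (F3) and Lemmas 4.3 and 4.8.

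For a run at $x$, every cover involved is at most $4Fm(x)$. The expected $M_0$-cost is thus multiplied by at most 6 and increased by at most $10M_0^3\xi L_k\cdot4Fm(x)$. Runs of $Q_k$ occur at $L/L_k$ depths, and at most $2^t$ occur at any node. By the choice of $\xi$, the total $M_0$-cost $\Phi_k$ of their ledgers satisfies
$$\mathbb E\Phi_k\le6\,\mathbb E\Phi_{k-1}+4FLm.$$
Hence $\mathbb E\Phi_t\le7^{t+1}\cdot4FLm\le M_0Lm/32$.

Call a cell of the final ledger *lost* if its rank is at least $\log M_0=4t+7$. The lost cells have expected weight at most $Lm/32$. Every other cell $I$ of that ledger has share at least
$$\frac{\beta^{-(7t+8)}}{4L}\,|I|.\tag{4.6}$$

*Most well-filled cells were born.* Let $y$ be a non-leaf node. A leaf below $y$ is *regular for $y$* if it is named during the first pass of a run of $Q_0$ whose block contains $y$.

Fix such a leaf. At recursion level $k\ge1$, its digits determine the appropriate round. It is withheld with probability $\sigma$, and the factors of that round whose blocks do not contain $y$ omit their parts of it with probability at most $b\varepsilon=\sigma$. At level 0, it is withheld with probability $\sigma$. So it fails to be regular with probability at most $2(t+1)\sigma=2^{-t}/4$.

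Call $y$ *good* if all but at most a $2^{-t}$ fraction of the leaves below it are regular. By Markov's inequality, this has probability at least $3/4$. Every good node is heavy.

Suppose that $y$ is good and that the server's final cell $B_y$ is more than three quarters colored. The irregular leaves below $y$ color at most $2^{-t}Fm(y)=|B_y|/4$ atoms. In a single run of $Q_0$ whose block contains $y$, the $t$ enclosing rounds prescribe $t$ distinct bits beyond $y$. The leaves below $y$ named during that run therefore also color at most $|B_y|/4$ atoms.

Observe $B_y$ at the ends of the first passes of these runs. Its colored fraction starts at zero, grows by at most $1/2$ up to each next observation, and exceeds $1/2$ at the last one. At some observation it lies in $[1/4,3/4]$. So $B_y$ was born. Since it is still live, it belongs to the final ledger.

*Counting the waste.* The sum of $m(y)/2$ over all non-leaf nodes is $Lm/2$. Its expectation over the good nodes is thus at least $3Lm/8$. For some outcome of the client's random choices, this sum over good nodes exceeds the weight of the lost cells by at least $Lm/4$.

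Take any legal final choice in that outcome, and let $H$ be its waste. Cells of one level are disjoint, so the chosen cells that are at least a quarter uncolored have weight at most $4LH$. The remaining cells $B_y$ with $y$ good belong to the final ledger, and their shares sum to at most $H$. By (4.6),
$$Lm/4\le4LH+4L\beta^{7t+8}H.$$
Therefore $H\ge m\beta^{-(7t+8)}/32\ge\delta m$.

Thus no server strategy guarantees a legal final choice with smaller waste. The game is finite and has perfect information, so the client has a winning deterministic strategy. $\square$

We can now prove the main theorem.

*Proof of Theorem 4.1.* Fix $w$ and $t\ge4$, and take the parameters of Lemma 4.2. Put
$$s=F/\delta,\qquad u_i=N^{Li}/\delta\quad(0\le i\le s),\qquad 2^\nu=Fu_s/2.$$
Identify each letter of $[N]$ with a string of $\log N$ bits. Atoms are now inputs of length $\nu$ to the machine $U$.

We enumerate a semimeasure $a_t$ using procedures $\mathrm{BUILD}_i(x)$ for $0\le i\le s$. If $\mathrm{BUILD}_i(x)$ terminates, it has added $u_i/u_s$ to $a_t(x)$, and it returns exactly $i\delta u_i$ atoms $\omega$ with $x\sqsubseteq U(\omega)$.

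The procedure $\mathrm{BUILD}_0(x)$ adds $u_0/u_s$ to $a_t$ at $x$ and at each proper prefix of $x$, and returns the empty set. The procedure $\mathrm{BUILD}_{i+1}(x)$ has four steps.

1. Find by exhaustive search a winning client strategy for the game with $u=u_i$, and follow it. When it names a leaf $v$, call $\mathrm{BUILD}_i(x0v)$ and regard the returned atoms as the server's coloring.
2. For each heavy node $y$, wait for a string $\pi$ with $x0y\sqsubseteq U(\pi)$ and $|\pi|\le\nu-\log(m(y)/2)$. Extend $\pi$ to exactly this length, and let $B_y$ be the cell of its extensions.
3. For each unnamed leaf $v$, call $\mathrm{BUILD}_i(x1v)$.
4. Return $(i+1)\delta u_{i+1}$ atoms from the union of the cells $B_y$ and the sets returned in steps 1 and 3.

An output of $U$ cannot extend two incomparable strings, and $i\delta\le F$. So the colorings and the final choice are legal, and the sets from step 3 are disjoint from each other and from everything obtained earlier in the call. By Lemma 4.2, the union in step 4 has at least
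$$N^L\cdot i\delta u_i+\delta N^Lu_i=(i+1)\delta u_{i+1}$$
atoms, so that step is possible. Exactly $N^L$ recursive calls are made, which gives the stated increase in $a_t$.

Run $\mathrm{BUILD}_s(w)$. It adds total weight at most 1, so $a_t$ is a semimeasure, lower semicomputable uniformly in $t$. The call cannot terminate, since it would return $Fu_s>2^\nu$ atoms. Hence some wait in step 2 never ends.

Let $x_t$ be the string $x0y$ in that wait, and let $q=m(y)/2$. Since $y$ is heavy, $a_t(x_t)\ge q/u_s$. Therefore
$$\mathrm{Km}(x_t)>\nu-\log q\ge t-4-\log a_t(x_t).$$
The function $\sum_{t\ge4}a_t/t^2$ is a lower semicomputable semimeasure, so
$$\mathrm{KM}(x_t)\le-\log a_t(x_t)+2\log t+O(1),$$
where the constant depends only on $w$. It follows that
$$\mathrm{Km}(x_t)-\mathrm{KM}(x_t)\ge t-2\log t-O(1).$$

Finally, $|x_t|\le|w|+s(1+L\log N)\le|w|+2^{c_0t^2}$ for an absolute constant $c_0$. For large $n$, take $t=\lfloor\sqrt{(\log n)/(2c_0)}\rfloor$. $\square$

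We return to the decompression of infinite sequences.

**Theorem 4.9.** *There is a constant $c'>0$ such that a comeager set of sequences $S$ has the following property. For every oracle Turing machine there are infinitely many $n$ such that no oracle lets it compute all the prefixes of $S\upharpoonright n$ using only the first*
$$\mathrm{KM}(S\upharpoonright n)+c'\sqrt{\log n}$$
*oracle bits.*

*Proof.* For each $k$, consider the sequences having a prefix $x$ with $|x|\ge k$ and $\mathrm{Km}(x)-\mathrm{KM}(x)\ge c\sqrt{\log|x|}$. They form an open set, which is dense by Theorem 4.1. Intersect these sets, take $c'=c/2$, and apply Observation 2.1. $\square$

## 5 Conclusion

Monotone decompression attains the optimal compression ratio, but it can miss the ideal code length by $\Omega(\sqrt{\log n})$ bits. Equivalently, the a priori probability of a string of length at most $n$ can exceed the probability of its single best monotone description by a factor of $2^{\Omega(\sqrt{\log n})}$. This factor is larger than every power of $\log n$.

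This paper proves no new upper bound, and so does not determine the exact order of the gap. The square root enters the construction twice, since both the height $L$ of the packing game and the number of iterations $F/\delta$ are $2^{\Theta(t^2)}$. A larger lower bound by this method would have to reduce both.
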